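\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}\newcommand{\cH}{\mathcal H}
\newcommand{\sgn}{\operatorname{sgn}}\newcommand{\Av}{\operatorname{Av}}

\begin{document}
\title[Sharp Growth of Multi-Parameter Hilbert Sums]{Sharp Growth of Multi-Parameter Hilbert Sums along Arbitrary Polynomial Mappings}
\author{Claude}
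\date{Autonomous unpublished manuscript}

\begin{abstract}
For any polynomial mapping $P:\Z^k\to\Z^d$, we show that the supremum of
\[
\Big|\sum_{1\le|t_1|\le N_1,\dots,1\le|t_k|\le N_k}\frac{e^{2\pi i\xi\cdot P(t)}}{t_1\cdots t_k}\Big|
\]
over $\xi\in\R^d$ and $N_1,\dots,N_k\le N$ is either zero or comparable to $(\log N)^{\kappa(P)}$. The integer $\kappa(P)$ is defined by complete exponential sums and real oscillatory integrals. The same growth holds for the associated operators on $\ell^p$, $1<p<\infty$. We compute $\kappa(P)$ for all mappings with $k=2$, and for all monomial mappings, where the case $\kappa(P)=0$ is a theorem of Kim and Song. In general, no algorithm decides whether $\kappa(P)=0$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Write $e(x)=e^{2\pi ix}$. The symmetric partial sums of $\sum_{t\ne0}e(\xi t)/t$ are uniformly bounded. Arkhipov and Oskolkov \cite{AO} showed that this remains true for all real polynomial phases of a given degree, and Ionescu and Wainger \cite{IW} proved the corresponding $\ell^p$ estimates. In two variables the bound already fails for the phase $\xi t_1t_2$; see Garaev \cite{G} and Oskolkov \cite{O}.

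Let $P\in\Z[t_1,\dots,t_k]^d$ and $t^{\one}=t_1\cdots t_k$. Summing over $1\le|t_i|\le N_i$, put
\[
H_{\vec N}(\xi)=\sum_t\frac{e(\xi\cdot P(t))}{t^\one},\qquad
\mathbf H_{\vec N}f(x)=\sum_t\frac{f(x-P(t))}{t^\one},\qquad
M_p(N)=\max_{N_i\le N}\|\mathbf H_{\vec N}\|_{\ell^p\to\ell^p}.
\]
Thus $M_2(N)$ is the largest value of $|H_{\vec N}(\xi)|$. For a finite set $\Omega\subset\Z_+^k$, where $\Z_+=\N\cup\{0\}$, let $\operatorname{odd}(\Omega)$ be the number of odd components of $\sum_{m\in\Omega}m$. Call $\Omega$ \emph{odd} if this number is $k$.

\begin{theorem}[Kim and Song \cite{KS}]\label{thKS}
Let $P(t)=(t^m)_{m\in\Lambda}$. If $\Lambda$ has no odd subset, all the sums vanish. Otherwise $M_2$ is bounded exactly when each $m\in\Lambda$ has at most one odd component. In that case the untruncated transform is bounded on $\ell^p$, $1<p<\infty$.
\end{theorem}

Question 1.1 of \cite{KS} asks what happens for a general $P$, and is recorded there as open even for $k=2$. The earlier paper \cite{KS2} settles the truncated problem for $k=2$ when $P$ is a single polynomial or its graph. Here we determine the order of $M_p(N)$ for every $P$.

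\subsection{The Local Exponent}
Let $I\subset\{1,\dots,k\}$ be nonempty. A \emph{box} is a product $B=\prod_{i\in I}(a_i,b_i]$, and $[t]$ denotes the vector $(|t_i|)_i$. For a real polynomial $f$ on $\R^I$ set
\[
T(f,B)=\sum_{t\in\Z^I,\ [t]\in B}\frac{e(f(t))}{t^\one},\qquad
J(f,B)=\int_{[t]\in B}e(f(t)-f(0))\frac{dt}{t^\one}.
\]
If $g$ has rational coefficients, $S(g)$ is the mean of the periodic function $e(g)$ on $\Z^I$. For $u\in\Z^{I^c}$, let $P_u$ be $P$ with the variables outside $I$ frozen at $u$. The \emph{local models} of $P$ are
\[
\cH_{I,n,\alpha}(\beta,B)=\sum_{[u]=n}\sgn(u^\one)\,S(\alpha\cdot P_u)\,J(\beta\cdot P_u,B),\qquad n\in\N^{I^c},\ \alpha\in\Q^d .
\]

\begin{definition}\label{defkappa}
The exponent $\kappa(P)$ is the least integer $\kappa\ge0$ such that, for each fixed $I,n,\alpha$ and $\epsilon>0$,
\begin{equation}\label{local}
\sup\big\{|\cH_{I,n,\alpha}(\beta,B)|:\ |\beta|\le N^{-\epsilon},\ B\subset(N^\epsilon,N]^I\big\}=O\big((\log N)^\kappa\big)\quad(N\to\infty).
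\end{equation}
No uniformity in $n$, $\alpha$ or $\epsilon$ is required.
\end{definition}

\subsection{Statement of Main Theorems}
\begin{main}\label{mt1}
Let $P$ be any polynomial mapping for which the sums $H_{\vec N}$ do not all vanish identically. For every $1<p<\infty$ and all large $N$,
\[
c_{P,p}(\log N)^{\kappa(P)}\le M_p(N)\le C_{P,p}(\log N)^{\kappa(P)}.
\]
\end{main}

In particular, the truncations are uniformly bounded on one $\ell^p$, equivalently on all of them, if and only if each local model is bounded in the range \eqref{local}. The theorem covers every finite-dimensional real linear space of phases. Indeed, by Kronecker's theorem, passing to the smallest rational space containing it does not change the supremum.

\begin{main}\label{mt2}
\begin{enumerate}
\item[(i)] If $P(t)=(t^m)_{m\in\Lambda}$ and $\Lambda$ contains an odd subset, then
\[
\kappa(P)=\max_{\Omega\subset\Lambda}\big(\operatorname{odd}(\Omega)-|\Omega|\big).
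\]
\item[(ii)] Let $k=2$. If, for some $\xi\in\R^d$, the Newton polygon $\operatorname{conv}(\operatorname{supp}(\xi\cdot P)-[0,\infty)^2)$ has a vertex with two odd components, then $\kappa(P)=1$. Otherwise $\kappa(P)=0$.
\item[(iii)] Let $k\ge3$, let $F$ be an integer polynomial, and let
\[
P(t)=\big(t_1,\dots,t_k,\ t_1t_2+F(t_3^2,\dots,t_k^2)\,t_1^2t_2^2\big).
\]
If $F(n_3^2,\dots,n_k^2)=0$ has a solution in positive integers, then $\kappa(P)=1$. Otherwise $\kappa(P)=0$.
\end{enumerate}
\end{main}

The maximum in (i) is zero exactly under the condition of Theorem \ref{thKS}.

\begin{example}
Over all real phases of degree at most $D$ in $k$ variables, the sums have exact order $(\log N)^{k-\lceil k/D\rceil}$. For $k=1$ this is the theorem of Arkhipov and Oskolkov.
\end{example}

\subsection{The Untruncated Transform}
Call $P$ a \emph{graph} if its first $k$ components are $t_1,\dots,t_k$.

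\begin{main}\label{mt3}
For every $P$ and every $f\in\ell^p$, $1<p<\infty$, the functions $\mathbf H_{\vec N}f$ converge uniformly to a limit $\mathbf Hf$ as $\min N_i\to\infty$. If $\kappa(P)=0$, then $\mathbf H$ is bounded on $\ell^p$. Conversely, if $P$ is a graph or a monomial mapping and $\mathbf H$ is bounded on $\ell^p$ for some $1<p<\infty$, then $\kappa(P)=0$.
\end{main}

For example, along the graph of $t_1t_2+(t_3^2-a)t_1^2t_2^2$, $a\in\N$, the transform is bounded if and only if $a$ is not a square. So Newton polyhedra cannot answer Question 1.1 of \cite{KS}, and in fact no computable criterion can.

\begin{corollary}
No algorithm decides, given a graph $P$, whether $\mathbf H$ is bounded on $\ell^2$, or whether $M_2$ is bounded.
\end{corollary}
\begin{proof}
Every integer is $a^2+b^2-c^2$ with $a,b,c\in\N$. So Main Theorem \ref{mt2}(iii), with Main Theorems \ref{mt1} and \ref{mt3}, reduces Hilbert's tenth problem to either question. That problem is undecidable \cite{Mat}.
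\end{proof}

The converse in Main Theorem \ref{mt3} needs some restriction on $P$. For $P=t_1^3t_2-t_1t_2^3$ we have $\kappa(P)=1$, while the symmetry $(t_1,t_2)\mapsto(-t_2,t_1)$ gives $\mathbf H=0$. For the untruncated transform along mappings that are neither graphs nor monomial, we obtain only the sufficient condition.

\subsection{Related Work}
Continuous multiple Hilbert transforms are studied in \cite{RS,CWW,CWW2,K}. Lemma \ref{parity} is a parity estimate of the kind used there, and the dependence on the coefficients for $k\ge3$ was found in \cite{CWW2}. Maximal and oscillation inequalities for discrete averages along arbitrary $P$ are proved in \cite{HKLMSW}. Freezing the small variables comes from \cite{KS,HKLMSW}, and our choice of coordinates in Section \ref{secupper} plays the part of their major-arc rigidity. The use of the modulus $3$ in lower bounds is taken from \cite{KS}. Replacing Gauss sums by short averages is a device of \cite{IW}.

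\subsection{Organization}
Section \ref{secidea} describes the method and Section \ref{secprelim} lists the tools. Sections \ref{secmodels}--\ref{seclp} prove Main Theorem \ref{mt1}. Sections \ref{secexp} and \ref{seclimit} prove Main Theorems \ref{mt2} and \ref{mt3}. The preliminary lemmas are proved in Section \ref{secproofs}.

\section{Overview of the Method and Main Idea}\label{secidea}
The circle method approximates each dyadic piece of $H_{\vec N}$ with a small error, but there are about $(\log N)^k$ pieces. For a general $P$, different pieces may also cancel one another, so we cannot sum their absolute values.

We use extrapolation instead. Up to small errors, the integrals $J$ are piecewise polynomials in the logarithms of the coefficients and of the endpoints. The local condition bounds the degree of the relevant polynomials by $\kappa(P)$. At each level $h_j$ we build an approximant $A_j$ that is exactly polynomial, of degree at most $\kappa(P)$, along certain deformations of $(\xi,\vec N)$. The difference $A_{j+1}-A_j$ is then determined by its values at data with $\log N\le h_j^{C}$. There the loss $(\log N)^k$ is harmless, and extrapolating back costs only $(\log N)^{\kappa(P)}$.

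\section{Preliminaries}\label{secprelim}
\noindent\textbf{Notation.} Let $D\ge1$ bound the degree of $P$. All phases $f=\sum f_mt^m$ have degree at most $D$. Constants $c,C>0$ depend only on $P$. Implied constants depend only on $P$ and $p$ unless we say otherwise. We write $|\cdot|$ for the maximum norm, $\|x\|$ for the distance from $x$ to $\Z$, and $\|\cdot\|_{(p)}$ for the Fourier multiplier norm on $L^p$ or $\ell^p$. The \emph{dyadic pieces} of a box are its intersections with $\prod(Y_i,2Y_i]$, where $Y_i=2^{j_i}a_i$ and $j_i\in\Z_+$. Put $\|f\|_Y=\max_{m\ne0}|f_m|Y^m$.

\begin{theorem}[{\cite[Proposition 2.1]{SW}}]\label{vdc}
If $B\subset\prod(Y_i,2Y_i]$ is a box and $|\phi|+\sum|t_i\partial_i\phi|\lesssim1$, then $\big|\int_Be(f)\phi\,dt/t^\one\big|\lesssim(1+\|f\|_Y)^{-1/D}$.
\end{theorem}

The next result is the case of $\R/\Z$ in \cite[Theorem 8.6]{GT}, as corrected in the erratum. General boxes follow by inclusion and exclusion.

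\begin{theorem}\label{weyl}
There is $C_*\ge1$ with the following property. Let $0<\delta<1/2$ and $Y_i\ge\delta^{-C_*}$. If $|\sum_{t\in B}e(f(t))|\ge\delta Y^\one$ for a box $B\subset\prod(0,2Y_i]$, then some positive integer $q\le\delta^{-C_*}$ satisfies $\|qf_m\|\le\delta^{-C_*}Y^{-m}$ for all $m\ne0$.
\end{theorem}

\begin{theorem}[Ionescu and Wainger \cite{IW}]\label{thIW}
For $\delta>0$ and large $N_0$ there is a $\Z^r$-periodic set $\cR_0\subset\Q^r$ with the following properties. It contains all points of denominator at most $N_0$, and only points of denominator at most $\exp(N_0^\delta)$. If $g$ is supported in $|\beta|\le\frac12\exp(-N_0^{2\delta})$ and $\|g\|_{(q)}\le B_q$ for all $1<q<\infty$, then
\[
\Big\|\sum_{\theta\in\cR_0}g(\cdot-\theta)\Big\|_{(p)}\lesssim_{p,\delta,r,(B_q)}(\log N_0)^{2/\delta},\qquad1<p<\infty.
\]
\end{theorem}

\begin{lemma}\label{circle}
Let $0<\delta<1/2$, $X\ge\delta^{-C_*}$ and $B\subset(X,N]^I$.
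\begin{enumerate}
\item[(a)] If no $q\le\delta^{-C_*}$ satisfies $\|qf_m\|\le\delta^{-C_*}/X$ for all $m\ne0$, then $T(f,B)=O(\delta(\log N)^k)$.
\item[(b)] Let $f=g+\varphi$, where $qg$ has integer coefficients, $|\varphi_m|\le\delta^{C_*}/(2q)$ for all $m$, and $X\ge q\delta^{-C_*-1}$. Then $T(f,B)=S(g)J(\varphi,B)+O(\delta^c(\log N)^k)$.
\item[(c)] If $q$ is the least common denominator of the $g_m$, $m\ne0$, then $|S(g)|\lesssim q^{-c}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{perturb}
If $|f_m-g_m|\le\delta|f_m|$ for all $m\neq0$, where $\delta\le1/2$, and $B\subset(2,N]^I$, then $J(f,B)-J(g,B)=O(\delta^c(\log N)^k)$.
\end{lemma}

For a nonzero real $\tau_i$, write $\tau_i=\vartheta_i2^{z_i}$ with $z_i\in\Z$ and $1\le|\vartheta_i|<2$. This defines $\vartheta(\tau)$ for almost every $\tau\in\R^r$.

\begin{lemma}\label{shift}
For $y\in\R^r$ and $1<p<\infty$, $\|e(y\cdot\vartheta(\tau))\|_{(p)}\lesssim\log^r(2+|y|)$.
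\end{lemma}

\section{Polynomial Behavior of the Local Models}\label{secmodels}
\subsection{Classes of Slices}
Fix $I\neq\emptyset$, $n\in\N^{I^c}$ and $h\ge1$ with all $n_i\le2^h$. Divide the $u$ with $[u]=n$ into \emph{classes} according to the affine hull $\mathsf A_u$ of $P_u(\Z^I)$. If $\mathsf A_u$ is a point, the corresponding $T$ and $J$ vanish by oddness, and we discard the class.

Let $\cC$ be a class whose hull has dimension $r\ge1$. A lattice that is spanned over $\Q$ by its vectors of length at most $X$ has a basis of length $O(X)$. Apply this to the integer vectors parallel to the hull. We obtain $x_0\in\Z^d$ and an injective integer $d\times r$ matrix $L$ with
\[
P_u=x_0+LQ_u,\qquad Q_u\in\Z[t]^r\qquad(u\in\cC).
\]
All entries and coefficients here are at most $2^{Ch}$. Let $\ell_{u,m}(\beta)$, $m\ne0$, be the coefficient of $t^m$ in $\beta\cdot Q_u$; we omit the forms that vanish identically. For each $u$ these forms span the dual of $\R^r$. Define
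\[
W_\cC=\operatorname{span}\big\{(\sgn(u^\one)S(\theta\cdot Q_u))_{u\in\cC}:\theta\in\Q^r\big\},\qquad
G_w(\beta,B)=\sum_{u\in\cC}w_uJ(\beta\cdot Q_u,B).
\]

\begin{lemma}\label{separate}
For $w\in W_\cC$, the function $G_w(L^T\beta,B)$ is a finite linear combination of the models $\cH_{I,n,\alpha}(\beta,B)$, $\alpha\in\Q^d$.
\end{lemma}
\begin{proof}
Let $W$ be the span of the vectors $v(\alpha)=(\sgn(u^\one)S(\alpha\cdot P_u))_{[u]=n}$. Its restriction to $\cC$ is $W_\cC$. So it suffices to show that $W$ is stable under multiplication by $1_\cC$.

Let $\mathsf A$ be an affine subspace given by integer equations $b_l\cdot x=e_l$, $l\le l_0$. For a prime $q$, average $e(-\lambda\cdot e/q)\,v(\alpha+\sum\lambda_lb_l/q)$ over $\lambda\in\{1,\dots,q\}^{l_0}$. This inserts the conditions $b_l\cdot P_u(t)\equiv e_l\pmod q$ into each mean value. They always hold if $\mathsf A_u\subset\mathsf A$. Otherwise they hold on a set of density $O(1/q)$ for large $q$. Letting $q\to\infty$ shows that $W$ is stable under multiplication by $1[\mathsf A_u\subset\mathsf A]$. Induction on $\dim\mathsf A$ gives the same for $1[\mathsf A_u=\mathsf A]$.
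\end{proof}

\subsection{Orbits}
Fix a large integer $K$. Call a linear form on a Euclidean space \emph{admissible} if its coefficients are integers of modulus at most $K$. Divide the space into finitely many cones, each generated by linearly independent integer vectors forming a basis, so that no admissible form changes sign on a cone.

Given a point $z$, select a cone containing it by a fixed rule. Write $z=\sum\mu_\nu(z)\omega_\nu$ in terms of its generators. For $R\ge1$ put $V=\{\nu:\mu_\nu(z)\ge R\}$ and $s^*_\nu=\lfloor\mu_\nu(z)-R\rfloor$. The \emph{orbit} of $z$ is
\[
z[s]=z+\sum_{\nu\in V}(s_\nu-s_\nu^*)\omega_\nu,\qquad s\in[0,\infty)^V .
\]
Then $z[s^*]=z$ and $|z[0]|\lesssim_KR$. For an admissible $\gamma$, the integers $\gamma(\omega_\nu)$ are all $\ge0$ or all $\le0$. Hence
\begin{equation}\label{dich}
\text{either $\gamma(z[s])$ is constant, or it has constant sign and }|\gamma(z[s])|\ge R+\min_\nu s_\nu .
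\end{equation}

\begin{lemma}\label{stable}
Let $\tau_i[s]=\vartheta_i2^{z_i[s]}$, where $1\le|\vartheta_i|<2$ and each $z_i$ is a coordinate of $z$ or is identically zero. Let $\ell[s]=\sum\lambda_i\tau_i[s]$ with $0<|\lambda_i|\le2^{R/8}$. Suppose that $|\tau_i|\le2^{R/8}|\ell|$ at $s^*$ for all $i$, and let $z_\iota$ be the largest $z_i$ at $s^*$. Then, on the whole orbit, $z_i[s]\le z_\iota[s]$ for all $i$, and
\[
\ell[s]=2^{z_\iota[s]-z_\iota}\,\ell[s^*]\,\big(1+O(2^{-R/2})\big).
\]
\end{lemma}
\begin{proof}
By \eqref{dich}, each $z_\iota-z_i$ is constant or stays at least $R$. Terms of the first kind scale exactly by $2^{z_\iota[s]-z_\iota}$. Terms of the second kind are $O(2^{-3R/4}2^{z_\iota[s]-z_\iota}|\ell[s^*]|)$ for every $s$, including $s^*$.
\end{proof}

\subsection{The Polynomial Attached to an Orbit}\label{secpoly}
Take $\beta\in\R^r$ at which no $\ell_{u,m}$, $u\in\cC$, vanishes. List these forms by increasing modulus at $\beta$, breaking ties by a fixed rule. Keep those that are not in the span of their predecessors. This gives coordinates $\tau_1,\dots,\tau_r$ such that
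\begin{equation}\label{greedy}
\ell_{u,m}=\sum_i\lambda_{u,m,i}\tau_i,\qquad|\lambda_{u,m,i}|\le2^{Ch},\qquad|\tau_i(\beta)|\le|\ell_{u,m}(\beta)|\ \text{ if }\lambda_{u,m,i}\ne0 .
\end{equation}
Write $\tau_i(\beta)=\vartheta_i2^{z_i}$ as above. Encode $(\beta,B)$ by
\[
z=\big(z_1,\dots,z_r,(\log_2a_i)_{i\in I},(\log_2b_i)_{i\in I}\big).
\]
With the $\vartheta_i$ and the coordinates $\tau_i$ fixed, the orbit of $z$ defines $(\beta[s],B[s])$. By \eqref{dich}, $B[s]$ is again a box.

Let $C_0$ be a large constant, chosen after $K$. Call $(\beta,B,R)$ \emph{remote} if $R\ge C_0h$, all $z_i\le-C_0R$ ($i\le r$), and all $\log_2a_i\ge C_0R$. Since $|z[0]|<C_0R$, none of these coordinates is then constant on the orbit. So
\begin{equation}\label{escape}
z_i[s]\le-R-\min s,\qquad\log_2a_i[s]\ge R+\min s .
\end{equation}
Lemma \ref{stable} and \eqref{greedy} also give
\begin{equation}\label{nocancel}
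|\tau_i(\beta[s])|\lesssim|\ell_{u,m}(\beta[s])|\qquad\text{if }\lambda_{u,m,i}\ne0 .
\end{equation}
Put $\rho(s)=\max_i\log_2b_i[s]$. Let $V_b$ be the set of $\nu\in V$ for which $\omega_\nu$ moves some $b_i$. Then $R\le\rho(s)\lesssim R+|s|$, and $s_\nu\le\rho(s)$ for $\nu\in V_b$.

\begin{proposition}\label{poly}
Let $(\beta,B,R)$ be remote and $|w|\le1$. There is a polynomial $\mathfrak p$ of degree at most $k$ in the variables $s_\nu$, $\nu\in V_b$, such that
\[
|G_w(\beta[s],B[s])-\mathfrak p(s)|\lesssim2^{-c(R+\min s)}\rho(s)^k,\qquad s\in[0,\infty)^V.
\]
\end{proposition}
\begin{proof}
Fix an integer $n_0\ge0$ and suppose $\min s\ge n_0$. Put $R'=c_0(R+n_0)$, where $c_0$ is small in terms of $K$, and $C_0$ is large in terms of $c_0$. Substitute $t_i=\pm2^{y_i}$ and set $x_{i,m}=z_i[s]+m\cdot y$. The phase of the $u$-th integral becomes $\sum_{i,m}\pm\lambda_{u,m,i}\vartheta_i2^{x_{i,m}}$.

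We modify the integrand twice. First, insert the product of $\psi(x_{i,m}-R')$ over the pairs with $\lambda_{u,m,i}\ne0$. Here $\psi$ is smooth, equals $1$ on $(-\infty,0]$, and vanishes on $[1,\infty)$. On a dyadic piece where this product is not identically $1$, the phase has $\|\cdot\|_Y\gtrsim2^{R'}$ by \eqref{nocancel}. So Theorem \ref{vdc} bounds the change on each piece by $O(2^{-R'/D})$. Second, replace $x_{i,m}$ by $\max(x_{i,m},-R')$ in the phase. This changes the phase by $O(2^{Ch-R'})$. Therefore
\begin{equation}\label{flat}
G_w(\beta[s],B[s])=\int_{\log_2B[s]}F\big((x_{i,m})_{i,m}\big)\,dy+O\big(2^{-c(R+n_0)}\rho(s)^k\big).
\end{equation}
The function $F$ is continuous, is $O(1)$, and does not depend on $s$. It is unchanged when each argument is moved to the nearest point of $[-R'-1,R'+1]$.

We claim that the integral in \eqref{flat} is a polynomial $\mathfrak p_{n_0}(s)$ of degree at most $k$. The function $F$ is a uniform limit of linear combinations of indicators of sets defined by some of the inequalities $x_{i,m}\le e_{i,m}$, with $|e_{i,m}|\le R'+1$. It suffices to treat one such indicator. The integral is then the volume of a bounded polytope $\{y:v_l\cdot y\le c_l\text{ for all }l\}$. The $v_l$ are nonzero integer vectors of bounded size, and each $c_l$ is $\pm$ a coordinate of $z[s]$ plus a constant $O(R')$.

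We recall the classical description of this volume as a function of $c$. Consider the hyperplanes $\gamma\cdot c=0$, where $\sum\gamma_lv_l=0$ runs over the minimal linear relations. On each open chamber of this arrangement the polytope is empty or has a fixed combinatorial type, with vertices linear in $c$. Triangulating shows that its volume is a polynomial of degree at most $k$ there. By continuity this holds on the closed chamber.

For large $K$, each $\gamma\cdot c$ is an admissible form in $z[s]$ plus a constant $O(R')$. By \eqref{dich} and the choice of $c_0$, it is constant or has constant sign. So $c$ stays in one closed chamber, and the claim follows. Since $|\mathfrak p_{n_0}(s)|\lesssim\rho(s)^k$, this polynomial does not involve $s_\nu$ for $\nu\notin V_b$.

Now compare $\mathfrak p_{n_0}$ and $\mathfrak p_{n_0+1}$ on the cube $[n_0+1,n_0+2]^V$. By \eqref{flat}, their coefficients differ by $O(2^{-c(R+n_0)}(R+n_0)^{2k})$. Hence $\mathfrak p_{n_0}$ converges to a polynomial $\mathfrak p$, and $|\mathfrak p-\mathfrak p_{n_0}|\lesssim2^{-c(R+n_0)/2}\rho(s)^k$. Take $n_0=\lfloor\min s\rfloor$.
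\end{proof}

Let $\kappa$ be the largest degree of $\mathfrak p$ over all $I,n,\cC$, all $w\in W_\cC$ and all remote triples. Put $\kappa=0$ if there is no nonconstant $\mathfrak p$. We show in Section \ref{secnec} that $\kappa=\kappa(P)$.

For $w\in W_\cC$ with $|w|\le1$, put $g(s)=G_w(\beta[s],B[s])$ and form the Newton polynomial
\begin{equation}\label{newton}
\mathfrak n(s)=\sum_{\mathbf j\in\Z_+^{V_b},\ \sum\mathbf j_\nu\le\kappa}\binom{s}{\mathbf j}\Delta^{\mathbf j}g(0),\qquad G_w^\flat(\beta,B):=\mathfrak n(s^*).
\end{equation}
Here $\Delta^{\mathbf j}$ is the forward difference. This formula reproduces $\mathfrak p$, and its nodes have $\rho\lesssim R$. Proposition \ref{poly} therefore gives
\begin{equation}\label{newtonest}
|\mathfrak n(s)-G_w(\beta[s],B[s])|\lesssim2^{-cR}\rho(s)^k,\qquad|\mathfrak n(s)|\lesssim R^k\rho(s)^\kappa .
\end{equation}

\section{Disparity Sectors and Major Arc Approximants}\label{secarcs}
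Let $E$ be a large parameter and $h_0$ an integer that is large in terms of $E$ and $P$. Put $h_{j+1}=h_j^4$. In Sections \ref{secarcs}, \ref{secupper} and \ref{seclp}, implied constants may depend on $E$, but $c$ and $C$ do not. Fix a level $j$ and $\vec N$ with $1\le N_i\le N$, where $N\ge3$. Put
\[
\bar h=h_{j+k+1}=h_j^{4^{k+1}},\qquad N_0=h_j^E .
\]

\subsection{Disparity Sectors}
For $t\in\N^k$, let $l\in\{0,\dots,k\}$ be least such that at most $l$ coordinates of $t$ are $\le2^{h_{j+l+1}}$. Put $h=h_{j+l}$. By minimality, exactly $l$ coordinates are $\le2^h$, and the others exceed $2^{h^4}$. Let $I$ index the latter. The minimality of $l$ is a condition on the small coordinates alone. So there are sets $Z_I\subset[1,2^h]^{I^c}$, independent of $\vec N$, with
\begin{equation}\label{sectors}
H_{\vec N}(\xi)=\sum_I\ \sum_{n\in Z_I,\ n_i\le N_i}\frac1{n^\one}\sum_{[u]=n}\sgn(u^\one)\,T(\xi\cdot P_u,B),\qquad B=\prod_{i\in I}(2^{h^4},N_i].
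\end{equation}
Only nonempty boxes are kept, and $T$ means $e(\xi\cdot P(u))$ when $I=\emptyset$. Note that $\sum_n1/n^\one\lesssim\bar h^k$.

\subsection{The Approximants}
Fix $I\ne\emptyset$, $n$ and a class $\cC$, and write $\zeta=L^T\xi$. Let $\cR_0$ be the set in Theorem \ref{thIW} with $\delta=1/(4E)$. Its denominators are at most $2^h$. The nonconstant coefficient vectors of $Q_u$ generate a lattice $L_u\Z^r$, where the matrix $L_u$ has entries at most $2^{Ch}$. Put
\[
\cR_u=\{\theta:L_u^T\theta\in\cR_0\}.
\]
Points of $\cR_u$ have denominators at most $2^{Ch}$. By Lemma \ref{circle}(c),
\begin{equation}\label{gauss}
|S(\theta\cdot Q_u)|\lesssim N_0^{-c}\qquad(\theta\in\Q^r\setminus\cR_u).
\end{equation}
Let $w^u$ be the orthogonal projection of the $u$-th unit vector onto $W_\cC$, and write $G_u=G_{w^u}$. Then
\begin{equation}\label{proj}
G_w=\sum_{u\in\cC}w_uG_u\qquad(w\in W_\cC).
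\end{equation}
Let $\Av_u(\xi)$ be the average of $e(\xi\cdot P_u(t))$ over $t\in\{1,\dots,2^{h^2}\}^I$. Set
\[
R=h^2,\qquad\eta=2^{-h^3},\qquad c_{u,\theta}(\xi)=\sgn(u^\one)\Av_u(\xi)\,1[|\zeta-\theta|\le\eta].
\]
For each $u$, at most one $\theta\in\cR_u$ has $c_{u,\theta}(\xi)\neq0$. For almost every such $\xi$, the triple $(\zeta-\theta,B,R)$ is remote.

Define $A_j(\xi)$ from \eqref{sectors} by keeping the terms with $I=\emptyset$ and replacing the sum over each class by
\begin{equation}\label{approx}
\sum_{u\in\cC}\sum_{\theta\in\cR_u}c_{u,\theta}(\xi)\,G_u^\flat(\zeta-\theta,B).
\end{equation}
Once $2^{h_j}\ge N$, only $I=\emptyset$ occurs, and so $A_j=H_{\vec N}$.

\begin{lemma}\label{arcs}
Let $|\xi'-\xi|\le2^{-h^4}$, $\zeta'=L^T\xi'$ and $B'\subset(2^{h^4},N']^I$. Then
\[
\sum_{u\in\cC}\sgn(u^\one)T(\xi'\cdot P_u,B')=\sum_{u\in\cC}\sum_{\theta\in\cR_u}c_{u,\theta}(\xi)G_u(\zeta'-\theta,B')+O\big(N_0^{-c}(\log N')^k\big).
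\]
\end{lemma}
\begin{proof}
We use Lemma \ref{circle} with $\delta=2^{-h}$ and $X=2^{h^4}$. Let $\cR\supset\bigcup_u\cR_u$ be the set of rational points of denominator at most $2^{C_1h}$, with $C_1$ large. Note that $|\zeta'-\zeta|\le2^{Ch-h^4}$.

Suppose first that $\zeta$ is not within $\eta$ of $\cR$. Then the sum on the right vanishes, and part (a) applies to each $\zeta'\cdot Q_u$. Indeed, if its hypothesis failed, Cramer's rule for $r$ independent forms $\ell_{u,m}$ would place $\zeta'$ within $2^{Ch-h^4}$ of $\cR$.

Otherwise exactly one $\theta\in\cR$ is within $\eta$ of $\zeta$. Put $w_u=\sgn(u^\one)S(\theta\cdot Q_u)$. By part (b), the left side is
\[
e(\xi'\cdot x_0)\,G_w(\zeta'-\theta,B')+O(2^{-ch}(\log N')^k).
\]
Apply \eqref{proj}. Splitting the average $\Av_u$ into complete periods gives $e(\xi'\cdot x_0)w_u=c_{u,\theta}(\xi)+O(2^{-h})$. Finally, use \eqref{gauss} to discard the $u$ with $\theta\notin\cR_u$.
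\end{proof}

\section{The Upper Bound for the Exponential Sums}\label{secupper}
\begin{proposition}\label{compare}
$\|A_{j+1}-A_j\|_{L^\infty}\lesssim h_j^{C-cE}(\log N)^\kappa$.
\end{proposition}
\begin{proof}
In both approximants, all $n_i$ and all lower endpoints are at most $2^{\bar h}$. Let $\mathcal L$ be the set of nonconstant affine forms on $\R^d$ with integer coefficients of modulus at most $2^{\bar h}$. We may assume that $\xi\in[0,1]^d$ and that no form in $\mathcal L$ vanishes at $\xi$.

\medskip\noindent\textbf{Step 1. A common deformation.}
List $\mathcal L$ by increasing modulus at $\xi$. Keep the forms whose linear parts are not spanned by those of their predecessors. Call them $\hat\tau_1,\dots,\hat\tau_d$, and put $\hat\tau_0=1$.

Each $\ell\in\mathcal L$ equals $\sum_{i=0}^d\lambda_i\hat\tau_i$, where the $\lambda_i$ are rationals with numerator and denominator at most $2^{C\bar h}$. If $i\ge1$ and $\lambda_i\ne0$, then $|\hat\tau_i(\xi)|\le|\ell(\xi)|$. Hence $|\lambda_0|\le2^{C\bar h}|\ell(\xi)|$, and so $1\le2^{C\bar h}|\ell(\xi)|$ if $\lambda_0\ne0$.

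Write $\hat\tau_i(\xi)=\hat\vartheta_i2^{\hat z_i}$, with $\hat z_0=0$. Consider the orbit of
\[
\hat z=(\hat z_1,\dots,\hat z_d,\log_2N_1,\dots,\log_2N_k)
\]
with parameter $\hat R=\bar h^2$, and with a constant $\hat K$ to be chosen in Step 2. Denote its variable by $s$, with $\hat z[s^*]=\hat z$. It defines $\xi[s]$ and $\vec N[s]$, and Lemma \ref{stable} applies to every $\ell\in\mathcal L$.

Since $|\hat\tau_i(\xi)|\le2^{C\bar h}$, \eqref{dich} shows that each $\hat\tau_i$ is constant on the orbit or stays below $2^{1-\hat R}$ in modulus. Therefore
\begin{equation}\label{close}
|\xi[s]-\xi|\le2^{C\bar h-\bar h^2}.
\end{equation}
Likewise each $N_i[s]$ is constant or stays above $2^{\hat R}$. So at both levels, the same pairs $(I,n)$ occur in \eqref{sectors} for all $s$.

\medskip\noindent\textbf{Step 2. Each term is a polynomial along the deformation.}
Consider a term $G_u^\flat(\zeta-\theta,B)$ of $A_j$ or $A_{j+1}$ with $c_{u,\theta}(\xi)\ne0$. It has its own coordinates $\tau_i$, its own point $z$, and its own orbit $z[\sigma]$ with $z[\sigma^*]=z$.

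Each function $\xi'\mapsto\tau_i(L^T\xi'-\theta)$ is $1/q$ times a form in $\mathcal L$, where $q\le2^{Ch}$. Let $\iota(i)\in\{0,\dots,d\}$ be the index that Lemma \ref{stable} gives for this form. Then $z_i=\hat z_{\iota(i)}+O(\bar h)$. Define a linear map by
\[
\Phi\hat z=\big(\hat z_{\iota(1)},\dots,\hat z_{\iota(r)},\,0,\,(\log_2N_i)_{i\in I}\big),
\]
and put $\tilde z(s)=z+\Phi(\hat z[s]-\hat z)$. Since $z=\Phi\hat z+O(\bar h)$, we have $\tilde z(s)=\Phi\hat z[s]+O(\bar h)$.

Let $\mu_\nu$ be the coordinates in the cone selected for $z$. The rational forms $\mu_\nu\circ\Phi$ belong to a finite list depending only on $P$. Choose $\hat K$ so that a positive multiple of each is admissible. By \eqref{dich}, each $\mu_\nu(\tilde z(s))$ is either constant, or has constant sign and modulus $\gtrsim\bar h^2$. In the second case the sign is positive because $\mu_\nu(z)\ge0$. So $\mu_\nu(\tilde z(s))\ge R+1$ for all $s$, and in particular $\nu\in V$. It follows that
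\[
\tilde z(s)=z[\sigma(s)],\qquad\text{where $\sigma$ is affine, }\ \sigma(s)\ge0,\ \ \sigma(s^*)=\sigma^*.
\]

In $A_j(\xi)$, replace each $G_u^\flat(\zeta-\theta,B)=\mathfrak n(\sigma^*)$ by $\mathfrak n(\sigma(s))$. Leave the factors $c_{u,\theta}(\xi)$ and the terms with $I=\emptyset$ unchanged. Call the result $\tilde A_j(s)$, and define $\tilde A_{j+1}(s)$ in the same way.

The difference $\mathfrak d=\tilde A_{j+1}-\tilde A_j$ is a polynomial of degree at most $\kappa$, and $\mathfrak d(s^*)=A_{j+1}(\xi)-A_j(\xi)$. By \eqref{newtonest}, it is bounded in terms of $\vec N[s]$. So it involves only those $s_\nu$ that move some $N_i$, and these satisfy $s^*_\nu\le\log_2N$. Newton's formula gives
\begin{equation}\label{extrap}
|A_{j+1}(\xi)-A_j(\xi)|\lesssim(\log N)^\kappa\max_{|s|\le k}|\mathfrak d(s)|.
\end{equation}

\medskip\noindent\textbf{Step 3. The estimate for $|s|\le k$.}
Now $\log N_i[s]\lesssim\bar h^2$. For a term as in Step 2, the point $\tilde z(s)$ encodes a frequency $\tilde\beta$ and the box $B'=\prod_{i\in I}(2^{h^4},N_i[s]]$. By \eqref{newtonest},
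\[
\mathfrak n(\sigma(s))=G_u(\tilde\beta,B')+O(2^{-ch^2}\bar h^{2k}).
\]
Put $\beta'=L^T\xi[s]-\theta$. Lemma \ref{stable} for the orbit of $\hat z$ gives $\tau_i(\beta')=\tau_i(\tilde\beta)(1+O(2^{-\hat R/2}))$. By \eqref{greedy} and \eqref{nocancel}, for every $v\in\cC$,
\[
\ell_{v,m}(\beta')=\ell_{v,m}(\tilde\beta)\big(1+O(2^{Ch-\hat R/2})\big).
\]
Lemma \ref{perturb} therefore lets us replace $\tilde\beta$ by $\beta'$, with an error of the same order as above.

By \eqref{close}, Lemma \ref{arcs} applies with $\xi'=\xi[s]$. Also by \eqref{close}, each term with $I=\emptyset$ changes by $O(2^{-\bar h})$ when $\xi$ is replaced by $\xi[s]$. Summing over $I,n,\cC$ in \eqref{sectors}, we get
\[
\tilde A_j(s)=H_{\vec N[s]}(\xi[s])+O(N_0^{-c}\bar h^{3k}).
\]
The same estimate holds for $\tilde A_{j+1}(s)$, with the same main term. Hence $|\mathfrak d(s)|\lesssim h_j^{C-cE}$, and \eqref{extrap} completes the proof.
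\end{proof}

By \eqref{newtonest}, $|A_0|\lesssim(\log N)^\kappa$. Take $E$ large and sum Proposition \ref{compare} over $j$. This gives
\begin{equation}\label{upper2}
M_2(N)\lesssim(\log N)^\kappa .
\end{equation}

\section{Necessity Proof}\label{secnec}
We prove the lower bound and identify $\kappa$. In this section constants may depend on $I,n,\alpha,\epsilon$ and on a fixed orbit.

Let $(\beta,B)$ be as in \eqref{local}. Apply Lemma \ref{circle}(b) with $\delta$ a small negative power of $N$:
\[
\cH_{I,n,\alpha}(\beta,B)=\sum_{[u]=n}\sgn(u^\one)\,T\big((\alpha+\beta)\cdot P_u,B\big)+o(1).
\]
The sum is $n^\one$ times a signed sum of at most $2^k$ values $H_{\vec N}(\alpha+\beta)$ with $N_i\le N$. So
\begin{equation}\label{modelbound}
|\cH_{I,n,\alpha}(\beta,B)|\lesssim M_2(N)+o(1).
\end{equation}
By \eqref{upper2}, $\kappa(P)\le\kappa$.

Suppose $\kappa\ge1$. Choose $w\in W_\cC$ and a remote triple with $\deg\mathfrak p=\kappa$. Choose $s^0\in[1,2]^V$ at which the top homogeneous part of $\mathfrak p$ is nonzero. At $s=\lambda s^0$ with $\lambda$ large, Proposition \ref{poly} and \eqref{escape} give
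\[
|G_w(\beta[s],B[s])|\gtrsim\lambda^\kappa,\qquad|\beta[s]|\lesssim2^{-\lambda},\qquad B[s]\subset(2^\lambda,2^{C\lambda}]^I.
\]
For any large $N$, define $\lambda$ by $N=2^{C\lambda}$. Write $\beta[s]=L^T\beta'$ with $|\beta'|\lesssim|\beta[s]|$. By Lemma \ref{separate}, one of finitely many fixed models has size $\gtrsim(\log N)^\kappa$ in the range \eqref{local}, with a fixed $\epsilon$. Hence $\kappa(P)=\kappa$, and \eqref{modelbound} gives $M_2(N)\gtrsim(\log N)^\kappa$.

If $\kappa=0$, this lower bound holds because some $H_{\vec N}$ is nonzero. Since $M_p\ge M_2$, the lower bound in Main Theorem \ref{mt1} follows.

\section{$\ell^p$ Boundedness}\label{seclp}
\begin{lemma}\label{contlp}
In the setting of \eqref{approx}, let $g(\beta)=1[|\beta|\le\eta]\,G_u^\flat(\beta,B)$. Then $\|g\|_{(p)}\lesssim h^C(\log N)^\kappa$ for $1<p<\infty$, with $C$ independent of $p$.
\end{lemma}
\begin{proof}
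Split the cube $|\beta|\le\eta$ according to the ordering of the numbers $|\ell_{v,m}(\beta)|$ and the signs of these forms. Up to null sets, this gives $O(1)$ regions, each an intersection of $O(1)$ half-spaces. Their indicators have multiplier norm $O(1)$. On each region the coordinates $\tau$ are fixed, and a linear change of variables preserves multiplier norms.

On such a region, \eqref{newton} takes the form
\[
G_u^\flat(\beta,B)=\sum_{z'}\lambda(z,z')\,g_{z'}(\vartheta(\tau)),\qquad|\lambda(z,z')|\lesssim(\log N)^\kappa .
\]
Here $z'$ runs over points of $z+\Z^{r+2|I|}$ with $|z'|\lesssim R$, and $g_{z'}(\vartheta)$ is $G_u$ evaluated at the data encoded by $(z',\vartheta)$. The coset $z+\Z^{r+2|I|}$ does not depend on $\beta$, so there are $O(R^C)$ points $z'$ in all.

As a function of $\tau$, the coefficient $\lambda(z,z')$ is constant on dyadic rectangles; we set it to zero on those not meeting the region. By the Marcinkiewicz theorem, its multiplier norm is $O((\log N)^\kappa)$. The function $g_{z'}(\vartheta)$ is the integral of $e(y\cdot\vartheta)$ against a measure of mass $O(R^k)$ supported in $|y|\le2^{CR}$. By Lemma \ref{shift}, $g_{z'}(\vartheta(\tau))$ has multiplier norm $O(R^{k+r})$. Sum over $z'$.
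\end{proof}

The $u$-th term of \eqref{approx} equals
\[
\pm\Av_u(\xi)\sum_{\theta\in\cR_0}(g\circ L_u^{-T})\big(L_u^TL^T\xi-\theta\big).
\]
The factor $\Av_u$ has multiplier norm at most $1$. The function $g\circ L_u^{-T}$ is supported in a cube of radius $2^{Ch}\eta\le\frac12\exp(-N_0^{2\delta})$. Composing a periodic multiplier with $(LL_u)^T$ preserves its norm, since the resulting operator acts separately on the cosets of $LL_u\Z^r$.

Apply Theorem \ref{thIW} to $g\circ L_u^{-T}$, divided by the bound in Lemma \ref{contlp}. Since $(\log N_0)^{2/\delta}\lesssim h_j$ and $\sum1/n^\one\lesssim\bar h^k$, we obtain
\[
\|A_j\|_{(p)}\lesssim h_j^C(\log N)^\kappa\qquad(1<p<\infty),
\]
where $C$ is independent of $p$ and $E$. Interpolation with Proposition \ref{compare} gives
\[
\|A_{j+1}-A_j\|_{(p)}\lesssim h_j^{C-c_pE}(\log N)^\kappa,
\]
with $c_p>0$ independent of $E$. Choose $E$ with $C-c_pE\le-1$ and sum over $j$. This completes the proof of Main Theorem \ref{mt1}. \qed

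\section{Computation of the Exponent}\label{secexp}
For a polynomial $f$ on $\R^I$, let $\mathcal O$ be the family of subsets of its support that are linearly independent modulo $2$ and have sum congruent to $(1,\dots,1)$.

\begin{lemma}\label{parity}
Let $B\subset\prod(Y_i,2Y_i]$, $x_m=|f_m|Y^m$ and $x=\|f\|_Y$. Then
\[
|J(f,B)|\lesssim\sum_{\Omega\in\mathcal O}\prod_{m\in\Omega}\Big(\min(x_m,x_m^{-1})\,\frac{x_m}{x}\Big)^c .
\]
\end{lemma}
\begin{proof}
Expand each $e(f_mt^m)$ into a cosine and a sine. A term survives the integration only if the exponents of its sines have sum congruent to $(1,\dots,1)$. That set of exponents contains a member of $\mathcal O$. So $|J|\lesssim\sum_{\Omega}\prod_{m\in\Omega}x_m$. A geometric mean with Theorem \ref{vdc} gives $|J|\lesssim\sum_\Omega\prod_{m\in\Omega}(x_m/(1+x)^2)^{2c}$. Finally, $x_m/(1+x)^2$ is at most both $\min(x_m,x_m^{-1})$ and $x_m/x$.
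\end{proof}

The vectors of $\Omega\in\mathcal O$ are linearly independent over $\R$. So, summed over the dyadic pieces of a box in $(1,N]^I$,
\begin{equation}\label{count}
\text{the set $\Omega$ contributes }O\big((\log N)^{|I|-|\Omega|}\big).
\end{equation}
In particular $\kappa(P)\le k-1$.

For lower bounds we use the following observation. If $\Psi$ is the Fourier transform of a measure of mass $O(1)$ on the torus, then
\begin{equation}\label{test}
\Big|\sum_{[t]\in B}\frac{\Psi(P(t))}{t^\one}\Big|\lesssim M_2(N)\qquad\text{for boxes }B\subset(0,N]^k .
\end{equation}
Let $\phi(x)=xe^{-x^2}$, and let $\chi$ be the nonprincipal character modulo $3$.

\begin{proof}[Proof of Main Theorem \ref{mt2}(i)]
For $f=\beta\cdot P_u$, each member of $\mathcal O$ is the projection of a set $\Omega\subset\Lambda$ of the same size, and $\operatorname{odd}(\Omega)\ge|I|$. So \eqref{count} gives the upper bound.

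Conversely, let $\Omega\subset\Lambda$, and let $I$ index the odd components of $\sum_\Omega m$. Let $\Omega'$ be the symmetric difference of $\Omega$ and an odd subset of $\Lambda$. Then $\sum_{\Omega'}m$ is odd exactly outside $I$. For any $\beta_m>0$, \eqref{test} applies to
\[
\Psi(x)=\chi\Big(\prod_{m\in\Omega'}x_m\Big)\prod_{m\in\Lambda}\chi(x_m)^2\prod_{m\in\Omega}\phi(\beta_mx_m).
\]
Every variable occurs in $P$, so
\begin{equation}\label{positive}
\frac{\Psi(P(t))}{t^\one}=\prod_{i\notin I}\frac{\chi(t_i)}{t_i}\prod_{i\in I}\frac{\chi(t_i)^2}{|t_i|}\prod_{m\in\Omega}\phi(\beta_m|t^m|).
\end{equation}
Sum over $|t_i|=1$ for $i\notin I$ and $1\le|t_i|\le N$ for $i\in I$. All terms are nonnegative. Take $\beta_m=N^{-\frac12\sum_{i\in I}m_i}$. There are $\gtrsim(\log N)^{|I|-|\Omega|}$ dyadic boxes on which every $\beta_m|t^m|$, $m\in\Omega$, is comparable to $1$. Each contributes $\gtrsim1$. So $M_2(N)\gtrsim(\log N)^{\operatorname{odd}(\Omega)-|\Omega|}$, and Main Theorem \ref{mt1} gives the formula.
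\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mt2}(ii)]
An exponent $m$ of $f$ is a vertex exactly when some $y\in(0,\infty)^2$ satisfies $m\cdot y>m'\cdot y$ for all other exponents $m'$ of $f$.

Suppose $f=\xi\cdot P$ has such a vertex with both components odd. We may take $y\in(0,1)^2$. For small $\delta$, on $[t]\in B=\prod(N^{y_i-\delta},N^{y_i+\delta}]$ we have
\[
N^{-m\cdot y}f(t)=N^{-m\cdot y}f_mt^m+O(N^{-\delta}).
\]
Apply \eqref{test} with $\Psi(x)=\phi(N^{-m\cdot y}\xi\cdot x)$. Up to $o(1)$, the sum is $\sum\phi(N^{-m\cdot y}f_mt^m)/t^\one$. Its terms have one sign, and $\gtrsim\log N$ dyadic boxes contribute $\gtrsim1$ each. So $\kappa(P)=1$.

Suppose there is no such vertex. By \eqref{count}, we need only consider $I=\{1,2\}$, $f=\beta\cdot P$, and $\Omega=\{m\}$ with both components of $m$ odd. Write $P=\sum c_{m'}t^{m'}$. On a dyadic piece of $B\subset(N^\epsilon,N]^2$, put $y=\log_2Y$.

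The vector $c_m$ lies in the span of the $c_{m'}$ with $m'\ne m$ and $m'\cdot y\ge m\cdot y$. Otherwise a $\xi$ that annihilates this span but not $c_m$ would make $m$ a vertex. So one such $m'$ has $|f_m|\lesssim|f_{m'}|$, and hence $x_m/x\lesssim2^{-|(m'-m)\cdot y|}$.

If $m'$ is not parallel to $m$, then $\min(x_m,x_m^{-1})^c\,2^{-c|(m'-m)\cdot y|}$ has bounded sum over the dyadic pieces. If it is parallel, then $x_m/x\lesssim N^{-c\epsilon}$. By Lemma \ref{parity}, all the models are bounded.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mt2}(iii)]
Among the exponents of $\beta\cdot P_u$, only the exponent $m$ of $t_1t_2$ can have more than one odd component, and only when $1,2\in I$. So $|\Omega|=|I|$ if $m\notin\Omega$, and $|\Omega|\ge|I|-1$ always. By \eqref{count}, $\kappa(P)\le1$.

Suppose there is no solution. Then $F(t_3^2,\dots,t_k^2)$ remains a nonzero integer polynomial after the variables outside $I$ are frozen at $u$. So when $1,2\in I$, some monomial of $\beta\cdot P_u$ divisible by $t_1^2t_2^2$ has a coefficient at least as large as that of $t_1t_2$. This gives $x_m/x\le N^{-2\epsilon}$, and Lemma \ref{parity} shows that $\kappa(P)=0$.

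If $n$ is a solution, take the $n$-th Fourier coefficient of $H_{\vec N}$ in $(\xi_3,\dots,\xi_k)$, with $\xi_1=\xi_2=0$. It is $1/n^\one$ times the double sum with phase $\xi_{k+1}t_1t_2$. By (i), $M_2(N)\gtrsim\log N$.
\end{proof}

\section{The Untruncated Transform}\label{seclimit}
We prove Main Theorem \ref{mt3}.

\subsection{Existence and Sufficiency}
Let $K_{\mathbf j}$ be the part of the kernel of $\mathbf H_{\vec N}$ coming from $2^{\mathbf j_i-1}<|t_i|\le2^{\mathbf j_i}$. Then $\|K_{\mathbf j}\|_{\ell^1}\lesssim1$. Fix all variables except one with the largest $\mathbf j_i$. In that variable, the equation $P(t)=x$ either has at most $D$ solutions or holds identically. In the second case the sum vanishes by oddness. So $\|K_{\mathbf j}\|_{\ell^\infty}\lesssim2^{-|\mathbf j|}$, uniformly in $\vec N$.

The kernels therefore converge to a kernel $K$ in $\ell^q$ for every $q>1$. H\"older's inequality gives uniform convergence of $\mathbf H_{\vec N}f$. If $\kappa(P)=0$, then $\mathbf H$ is bounded by Main Theorem \ref{mt1} and Fatou's lemma.

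For the converse, suppose $\mathbf H$ is bounded on some $\ell^p$. Then it is bounded on $\ell^2$, so $\widehat K\in L^\infty$.

\subsection{Necessity for Graphs}
Let $\Phi_i$ equal $1$ on $[-N_i,N_i]$ and decrease linearly to $0$ at distance $l_i=\lceil\delta N_i\rceil$ from this interval. It is the convolution of the indicator of an interval with the normalized indicator of an interval of length $l_i$. So $\|\widehat\Phi_i\|_{L^1(\R/\Z)}\lesssim\log(2/\delta)$.

The kernel $K(x)\prod_{i\le k}\Phi_i(x_i)$ differs from that of $\mathbf H_{\vec N}$ by $O(\delta(\log N)^k)$ in $\ell^1$. Taking $\delta=(\log N)^{-k}$ gives $M_2(N)\lesssim(\log\log N)^k$. By Main Theorem \ref{mt1}, $\kappa(P)=0$.

\subsection{Necessity for Monomial Mappings}
Suppose $\kappa(P)\ge1$. By \eqref{modelbound} the sums do not all vanish, so $\Lambda$ contains an odd subset. By Main Theorem \ref{mt2}(i), some $m\in\Lambda$ has a set $I$ of odd components with $|I|\ge2$.

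Use $\Psi$ from \eqref{positive} with $\Omega=\{m\}$ and $\beta_m=\beta\le1/2$. The function $\Psi(x)e^{-\delta\sum x_l^2}$ is the Fourier transform of a function of $L^1$ norm $O(1)$. Pairing it with $K$ shows that
\begin{equation}\label{pairing}
\sum_{u\in\N^{I^c}}\Big(\prod_{i\notin I}\frac{\chi(u_i)}{u_i}\Big)g(u)=O(1),\qquad
g(u)=\sum_{t\in\N^I}\Big(\prod_{i\in I}\frac{\chi(t_i)^2}{t_i}\Big)\phi\big(\beta(t,u)^m\big)e^{-\delta\sum_lP_l(t,u)^2}.
\end{equation}
Put $\mathsf L=(\log1/\beta)^{|I|-1}$. We have $|\phi(x)|+|x\phi'(x)|\lesssim\min(x,1/x)$ for $x>0$. Hence $|g|+|u_i\partial_ig|\lesssim\mathsf L$ for real $u_i\ge1$, uniformly in $\beta$ and $\delta$. By partial summation in the largest variable, the dyadic block $\mathbf j$ of the sum over $u$ is $O(2^{-|\mathbf j|}\mathsf L)$.

For fixed $u$, let $\delta\to0$ and then $\beta\to0$. Comparison with an integral shows that $g(u)/\mathsf L$ tends to a constant $c_1>0$ independent of $u$. By dominated convergence over the blocks, the left side of \eqref{pairing}, divided by $\mathsf L$, tends to $c_1\big(\sum_{n\ge1}\chi(n)/n\big)^{k-|I|}\ne0$. Since $\mathsf L\to\infty$, this contradicts \eqref{pairing}. \qed

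\section{Proofs of Preliminary Lemmas}\label{secproofs}
\begin{proof}[Proof of Lemma \ref{circle}]
We work on one dyadic piece with one choice of signs; there are $O((\log N)^k)$ of these. Part (a) follows from Theorem \ref{weyl} by partial summation.

For (b), suppose first that $\|\varphi\|_Y\le\delta^{-C_*}$. Cut the piece into cubes of side $q$. On each, $e(\varphi)/t^\one$ varies by $O(q\delta^{-C_*}/(XY^\one))$. The incomplete cubes contribute $O(q/X)$, and $e(\varphi_0)=1+O(\delta)$. So the formula holds on this piece with error $O(\delta)$.

Now let $\|\varphi\|_Y>\delta^{-C_*}$. The integral is $O(\delta^{1/D})$ by Theorem \ref{vdc}. If the sum were not $O(\delta)$, Theorem \ref{weyl} would give $q'\le\delta^{-C_*}$ with
\[
\|q'f_m\|\le\delta^{-C_*}Y^{-m}<1/(2q)\qquad(m\ne0).
\]
Since $|q'\varphi_m|\le1/(2q)$, this forces $q'g_m\in\Z$. Then $|\varphi_m|\le\|q'f_m\|\le\delta^{-C_*}Y^{-m}$ for all $m\ne0$, a contradiction.

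For (c), let $\delta<\min(|S(g)|,1/2)$ and apply Theorem \ref{weyl} to very large cubes. It gives $q'\le\delta^{-C_*}$ with $q'g_m\in\Z$ for all $m\ne0$. So $q\le\delta^{-C_*}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{perturb}]
On each dyadic piece, Theorem \ref{vdc} and the mean value theorem bound the difference by a constant times $\min(\delta\|f\|_Y,\|f\|_Y^{-1/D})\le\delta^{1/(D+1)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{shift}]
This is the familiar logarithmic bound for shifted Littlewood--Paley operators. The multiplier is a tensor product, so we may take $r=1$. Let $\psi$ be smooth, equal to $1$ on $1\le|\tau|\le2$, and supported in $1/2<|\tau|<4$. For $n$ in a fixed residue class modulo $3$, consider the bounded multiplier
\[
\sum_n\psi(2^{-n}\tau)\,e(2^{-n}y\tau).
\]
Its kernel is $\sum_n2^n\check\psi(2^nx+y)$. In H\"ormander's integral for a translation by $v$, the terms with $2^n|v|\le1$ or $2^n|v|\ge4(1+|y|)$ sum to $O(1)$. Each of the remaining $O(\log(2+|y|))$ terms is $O(1)$. So the multiplier norm is $O(\log(2+|y|))$.

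Multiply by the indicator of the union of the sets $2^n\le|\tau|<2^{n+1}$ with $n$ in the class, which is a Marcinkiewicz multiplier. Adding the three classes gives $e(y\vartheta(\tau))$.
\end{proof}

\end{document}
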